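\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\newtheorem*{remark}{Remark}

\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\An}{\mathfrak{A}}
\newcommand{\Lat}{\mathfrak{L}}
\newcommand{\Wd}{\mathfrak{W}}
\newcommand{\Db}{\mathfrak{D}}
\newcommand{\Gr}{\mathfrak{G}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bP}{\mathbf{\Pi}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\LO}{\mathrm{LO}}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\ot}{\mathrm{ot}}
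\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\tuple}[1]{\langle #1\rangle}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\cat}{{}^\frown}

\title{How unprovable can a decidability theorem be?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ko{\l}odziejczyk and Michalewski showed that, over $\Pi^1_2$-comprehension, Rabin's decidability theorem is equivalent to a determinacy principle for Boolean combinations of $F_\sigma$ sets. We show that equivalences of this kind continue beyond $\zfc$. The first-order theory of the analytic sets of reals, with inclusion and Borel isomorphism, is decidable if and only if all analytic games are determined, that is, if and only if every real has a sharp. The same is true of the partial order of Wadge degrees of analytic sets. If some real has no sharp, both theories are many-one equivalent to true second-order arithmetic.

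The decision procedure comes from a classification of finite tuples of analytic sets, up to Borel automorphism, by labelled trees and cardinalities. Under projective determinacy it also decides the lattice of $\bS^1_n$ sets for each $n$. The converse combines the covering lemma and global square with a count of types in the ordinal $\omega_1$.
\end{abstract}

\section{Introduction}

Most decidability theorems have elementary proofs. Rabin's theorem on the monadic theory of the binary tree \cite{rabin} is an exception, and Ko{\l}odziejczyk and Michalewski \cite{km} explained why. Over $\Pi^1_2$-comprehension it is equivalent to the determinacy of all Boolean combinations of $F_\sigma$ sets, and also to a reflection principle. Hence it cannot be proved from $\Delta^1_3$-comprehension. Pacheco and Yokoyama \cite{py} later proved the equivalence of the determinacy and reflection principles over $\mathsf{ACA}_0$. These statements are strong by the standards of reverse mathematics, but they all follow from $\Pi^1_3$-comprehension. This leaves open how much strength the mere existence of a decision procedure can have.

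A natural place to look is among theories of definable sets of reals. Rabin deduced from his theorem that the lattice of $F_\sigma$ sets has a decidable theory, even when the order of the real line is added. Manthe \cite{manthe} proved that the monadic theory of the line is decidable for Borel set quantifiers, and for projective ones under projective determinacy. He also noted that a projective well-ordering of the reals makes the latter theory undecidable. The decidability of the monadic theory of $\omega_2$ depends on set theory as well \cite{gms}. These results give sufficient conditions for decidability and for undecidability. They do not derive a set-existence axiom from the assumption that a theory is decidable.

We prove that a decidability statement can be exactly as strong as a large cardinal axiom. Let $\An$ be the structure whose elements are the analytic sets of reals, with the relations of inclusion and Borel isomorphism. It is the descriptive set-theoretic version of the algebra of all sets with equinumerosity, whose theory is decidable by Feferman and Vaught \cite{fv}. Our main result, a theorem of $\zfc$, is that
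\begin{center}
\emph{the theory of $\An$ is decidable if and only if every real has a sharp.}
\end{center}
By the theorems of Martin and Harrington, the right-hand side is equivalent to analytic determinacy. There is no intermediate case: if a sharp is missing, the theory of $\An$ is many-one equivalent to true second-order arithmetic. The same dichotomy holds for the Wadge degrees of analytic sets. We know of no earlier natural decidability statement that is equivalent to a large cardinal axiom.

The closest earlier results are those of Steel \cite{steel80} and Harrington \cite{harrington}: all non-Borel analytic sets are Borel isomorphic exactly when every real has a sharp. So one sentence about $\An$ was known to express determinacy. This does not settle decidability in either direction, since the other sentences must still be decided, and a theory in which this sentence is false might be decidable too. The argument of \cite{km} does not apply either. There the base theory proves each level of determinacy from the previous one, and the decision procedure supplies an instance of induction. Here the decision procedure has to yield new reals.

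For the positive direction, we extend Steel's theorem from single sets to finite tuples. The invariants are finite labelled trees, as in the Wadge theory of Borel partitions \cite{selivanov,kihara}. The dichotomy behind the classification comes from a Wadge-type game, like the separation games of \cite{manthe}. The proof also shows that, under projective determinacy, all the lattices $(\bS^1_n,\subseteq)$ have decidable theories.

For the converse, we need infinitely many strongly independent analytic sets, and we may assume only that some sharp does not exist. Incomparable analytic sets were constructed in $L$ and its set-generic extensions in \cite{hrbacek,hs}. Class forcing, however, can make natural examples comparable without adding $0^\#$ \cite{welch}. Our sets use the covering lemma, together with S.~Friedman's iterated square sequences \cite{friedman99}, which distinguish infinitely many kinds of singular cardinals. We then code graphs by join-prime elements, a method used for labelled forests in \cite{ks}.

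The paper is arranged in the following way. Section~\ref{sec:basic} fixes notation and states the results that we quote. Section~\ref{sec:dec} derives decidability from determinacy. Section~\ref{sec:ind} constructs the independent sets, and Section~\ref{sec:undec} uses them to interpret second-order arithmetic. Section~\ref{sec:main} collects the equivalences. It adds one more: inclusion alone can express determinacy by a single sentence.

\section{Basic notions}\label{sec:basic}

We work in $\zfc$. Standard facts of descriptive set theory are taken from \cite{kechris,moschovakis}. Cantor space is $\Cc=2^\omega$, Baire space is $\Nn=\omega^\omega$, and $\cont=2^{\aleph_0}$.

\subsection{Analytic sets}

Two subsets $A,B$ of a Polish space are \emph{Borel isomorphic}, $A\cong B$, if there is a bijection between them under which the relatively Borel sets correspond. For an uncountable Polish space $X$, put
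\[\An=(\bS^1_1(X),\subseteq,\cong),\qquad \Lat=(\bS^1_1(X),\subseteq).\]
Up to isomorphism, neither structure depends on $X$. We use $X=\Cc$ in Section~\ref{sec:dec} and $X=\Nn$ in Sections~\ref{sec:ind} and~\ref{sec:undec}. By Souslin's theorem, the Borel sets are the complemented elements of $\Lat$, so they form a definable class.

Let $A,B\subseteq\Nn$. A \emph{reduction} of $A$ to $B$ is a map $g\colon\Nn\to\Nn$ with $A=g^{-1}[B]$. We write $A\le_B B$, $A\le_W B$ or $A\le_1 B$ if there is a reduction that is, respectively, Borel, continuous, or continuous and injective. The partial order of $\le_W$-degrees of analytic sets is denoted by $\Wd$. The \emph{sum} of a sequence of sets is
\[\textstyle\bigoplus_i A_i=\{i\cat x: i\in\omega,\ x\in A_i\}.\]
A finite sum is formed by repeating the last term. Sums and the three reducibilities are compatible with passing to complements.

We write $A\sqsubseteq B$ if $A\cong B\cap R$ for some Borel $R$. This preorder is definable in $\An$.

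\begin{lemma}\label{lem:compare}
If $A\le_1B$, then $A\le_WB$ and $A\sqsubseteq B$. If $B\ne\Nn$, then each of the last two statements implies $A\le_BB$.
\end{lemma}
\begin{proof}
A continuous injection is a Borel isomorphism onto a Borel set, which gives the first statement. An isomorphism of $A$ with $B\cap R$ extends to an isomorphism between Borel supersets of these sets \cite[Section~12]{kechris}, and we can take the second superset inside $R$. Sending all remaining points to a fixed point outside $B$ gives a Borel reduction.
\end{proof}

\subsection{Determinacy, sharps and covering}

Besides Borel determinacy, we use the following theorem.

\begin{theorem}[Martin, Harrington; see \cite{harrington}, {\cite[\S31]{kanamori}}]\label{thm:mh}
The following are equivalent: all analytic games are determined; all games given by finite Boolean combinations of analytic sets are determined; $a^\#$ exists for every real $a$.
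\end{theorem}

The absence of a sharp will be used only through two consequences of the covering lemma.

\begin{theorem}[Jensen; see {\cite[Chapter~18]{jech}}]\label{thm:cover}
Suppose that $a\subseteq\omega$ and that $a^\#$ does not exist.
\begin{itemize}
\item[(a)] If $\lambda$ is a singular cardinal, then $(\lambda^+)^{L[a]}=\lambda^+$.
\item[(b)] If $\alpha\ge\omega_2$ is a limit ordinal and $\cf(\alpha)<|\alpha|$, then $\alpha$ is singular in $L[a]$.
\end{itemize}
\end{theorem}

We also need global square. Its construction is local: $C_\alpha$ is defined uniformly from the first level of the constructible hierarchy over which $\alpha$ is singular.

\begin{theorem}[Jensen; see \cite{jensen,fk,friedman00}]\label{thm:square}
Let $a\subseteq\omega$. In $L[a]$ there is a sequence $\tuple{C_\alpha}$, indexed by the singular limit ordinals, such that:
\begin{itemize}
\item[(a)] $C_\alpha$ is closed and unbounded in $\alpha$, and $\ot(C_\alpha)<\alpha$;
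\item[(b)] if $\beta<\alpha$ is a limit point of $C_\alpha$, then $\beta$ is singular and $C_\beta=C_\alpha\cap\beta$;
\item[(c)] a single formula defines $\tuple{C_\alpha:\alpha<\kappa}$ over $(L_\kappa[a],\in,a)$ for all uncountable cardinals $\kappa$.
\end{itemize}
\end{theorem}

\subsection{Codes}

We regard binary relations on $\omega$ as points of $\Nn$, and we use $\tuple{\cdot,\cdot}$ and $\tuple{\cdot,\cdot,\cdot}$ for recursive homeomorphisms of $\Nn^2$ and $\Nn^3$ with $\Nn$. The space of linear orders on $\omega$ is $\LO$, and $\WO$ is the set of well-orders. The order type of $w\in\WO$ is $|w|$. By the \emph{boundedness theorem}, the order types in an analytic subset of $\WO$ have a countable bound.

A relation $m$ \emph{codes} $L_\gamma[a]$ if $(\omega,m)\cong(L_\gamma[a],\in)$. The codes of a given level form a Borel set, and the codes of all levels form a coanalytic set. First-order properties of $L_{|w|}[a]$ can be checked uniformly in a $\Delta^1_1(w,a)$ way for $w\in\WO$.

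We use the usual Borel codes, which are labelled well-founded trees. A code $c$ for a Borel set $B_c\subseteq\Nn\times\omega^2$ determines a Borel function $F_c\colon\Nn\to\Nn$: let $F_c(x)(i)$ be the least $j$ with $(x,i,j)\in B_c$, or $0$ if there is none. Every Borel function has this form. The set of codes is coanalytic, and on it the relation $F_c(x)=y$ agrees with an analytic relation. The codes of rank at most a given countable ordinal form a Borel set, on which $(c,x)\mapsto F_c(x)$ is Borel.

\paragraph{Notational convention.} In a generic extension, the name of a Borel, analytic or coanalytic object refers to the object with the same definition. By Shoenfield's theorem, inclusions between finite Boolean combinations of analytic sets persist to generic extensions. In particular, Borel reductions between coanalytic sets remain reductions.

\section{Decidability}\label{sec:dec}

Throughout this section we make one of two assumptions:
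\begin{itemize}
\item $\Gamma=\bP^1_1$, and all analytic games are determined; or
\item $\Gamma$ is $\bP^1_{2n+1}$ or $\bS^1_{2n+2}$ for some $n$, and all projective games are determined.
\end{itemize}
In both cases, $\Gamma$ contains the Borel sets and is closed under Borel preimages, countable unions and countable intersections. It has universal sets and the reduction property. Finite Boolean combinations of sets in $\Gamma$ are determined and have the perfect set property. Let $\Delta$ be the class of sets that belong to $\Gamma$ together with their complements.

\begin{theorem}\label{thm:dec}
The theory of $(\Gamma,\subseteq)$ is decidable, by an algorithm that does not depend on $\Gamma$. If all analytic games are determined, then $\Th(\An)$ is decidable.
\end{theorem}

We prove the theorem by classifying finite tuples from $\Gamma$.

\subsection{Trees and liftings}

Let $P$ be a finite partial order. A \emph{forest} is a finite partial order in which the elements below any given element form a chain. A \emph{tree} is a forest with a least element, its \emph{root}. We write $F_v$ for the tree $\{u\in F:u\ge v\}$. A forest \emph{over $P$} carries a monotone labelling $\ell\colon F\to P$. We write $F\to F'$ if there is a monotone label-preserving map from $F$ to $F'$.

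A tree over $P$ is \emph{strict} if its labels strictly increase along edges and no two siblings have isomorphic subtrees. We identify isomorphic trees. There are finitely many strict trees over $P$, and they can be listed effectively. For every tree $t$ over $P$ there is a strict $t'$ with $t\to t'\to t$: contract the edges whose ends have equal labels, and then delete repeated sibling subtrees, starting from the leaves.

For $Z\subseteq\Cc$, a function $f\colon Z\to P$ is a \emph{$\Gamma$-map} if $\{x:f(x)\ge p\}\in\Gamma$ for every $p\in P$. The composition of a $\Gamma$-map with a monotone map is a $\Gamma$-map. A tuple $B_1,\dots,B_n\in\Gamma$ is the same thing as the $\Gamma$-map $x\mapsto\{i:x\in B_i\}$ into the power set $P_n$ of $\{1,\dots,n\}$. A \emph{lifting} of $f$ is a $\Gamma$-map $h$ into a forest over $P$ such that $\ell\circ h=f$.

\begin{lemma}\label{lem:lift}
\begin{itemize}
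\item[(a)] Every $\Gamma$-map $f\colon Z\to P$ has a lifting.
\item[(b)] For every tree $t$ there is a $\Gamma$-map $U_t\colon\Cc\times\Cc\to t$ such that every $\Gamma$-map $\Cc\to t$ has the form $U_t(z,\cdot)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $F$ consist of the nonempty strictly increasing sequences from $P$, ordered by extension and labelled by their last terms. We define sets $Y_\sigma\in\Gamma$ for $\sigma\in F$. The sets $Y_{\tuple p}$ are obtained by reducing the sets $\{f\ge p\}$, so they partition $Z$. Given $Y_\sigma$, the sets $Y_{\sigma\cat q}$ are obtained by reducing the sets $Y_\sigma\cap\{f\ge q\}$ for $q>\ell(\sigma)$. Let $h(x)$ be the longest $\sigma$ with $x\in Y_\sigma$. Then $\{h\ge\sigma\}=Y_\sigma$ and $\ell(h(x))=f(x)$.

(b) Take sets $G_v\subseteq\Cc\times\Cc$ in $\Gamma$, for $v\in t$, that are simultaneously universal for families indexed by $t$. Put $Y_{\mathrm{root}}=\Cc\times\Cc$. Given $Y_v$, obtain the sets $Y_u$ for the children $u$ of $v$ by reducing the sets $Y_v\cap G_u$. Let $U_t(z,x)$ be the largest $v$ with $(z,x)\in Y_v$. Suppose that the $z$-section of each $G_v$ is $\{h\ge v\}$. These sections are nested along edges and disjoint for siblings, so the construction does not change them. Thus $U_t(z,\cdot)=h$.
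\end{proof}

\begin{definition}
Let $f\colon\Cc\to P$ be a $\Gamma$-map and let $t$ be a tree over $P$.
\begin{itemize}
\item $f$ \emph{realizes} $t$ if for every $\Gamma$-map $h\colon\Cc\to t$ there is a continuous injection $e\colon\Cc\to\Cc$ with $f\circ e=\ell\circ h$.
\item $f$ \emph{omits} $t$ if there are sets $W_v\in\Gamma$, for $v\in t$, such that $W_{\mathrm{root}}=\Cc$ and every $x\in W_v$ with $f(x)=\ell(v)$ belongs to $W_u$ for some child $u$ of $v$.
\end{itemize}
Let $T_f$ be the set of strict trees realized by $f$, and let $c_f(p)=|f^{-1}(p)|$. The \emph{invariant} of $f$ is the pair $(T_f,c_f)$.
\end{definition}

In the first clause, the domain of $h$ may be replaced by any space homeomorphic to $\Cc$. If $f$ realizes $t$ and $s\to t$, then $f$ realizes $s$. By the perfect set property, $c_f$ takes values in $\omega\cup\{\aleph_0,\cont\}$, and the one-point tree labelled $p$ is realized exactly when $c_f(p)=\cont$. Let $Z_f$ be the union of the uncountable fibres of $f$. Its complement is countable.

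\begin{lemma}\label{lem:game}
If $t$ is a strict tree with at least two nodes, then $f$ realizes $t$ or omits $t$.
\end{lemma}
\begin{proof}
Identify $\Cc\times\Cc$ with $\Cc$ and write $U=U_t$. Consider the game in which I produces $x\in\Cc$, II produces $y\in\Cc$, and II wins if $f(y)=\ell(U(x))$. This game is determined.

If I wins, there is a continuous $\sigma$ with $\ell(U(\sigma(y)))\ne f(y)$ for all $y$. Put $W_v=\{y:U(\sigma(y))\ge v\}$. If $y\in W_v$ and $f(y)=\ell(v)$, then $U(\sigma(y))>v$. Hence these sets show that $f$ omits $t$.

If II wins, then by universality every $\Gamma$-map $h$ into $t$ satisfies $f\circ g=\ell\circ h$ for some continuous $g$. We make $g$ injective by an argument of Harrington (see \cite{steel80}). Fix nodes $v_2,v_3$ with different labels. For $z\in\{0,1,2,3\}^\omega$, let $z'$ be the subsequence of its binary digits. Put $h'(z)=h(z')$ if $z'$ is infinite, $h'(z)=v_2$ if $z$ is eventually $2$, and $h'(z)=v_3$ in all other cases. This is a $\Gamma$-map, so $f\circ g=\ell\circ h'$ for some continuous $g$.

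For each finite word $s$ we have $g(s2^\omega)\ne g(s3^\omega)$. Hence for some $m=m(s)$ the cylinders determined by $s2^m$ and $s3^m$ have disjoint images. Define $s_\emptyset=\emptyset$, $s_{r0}=s_r2^{m(s_r)}0$ and $s_{r1}=s_r3^{m(s_r)}1$. Then $e(x)=g(\bigcup_i s_{x\res i})$ is a continuous injection with $f\circ e=\ell\circ h$.
\end{proof}

The next two lemmas show that $T_f$ determines the simplest lifting of $f$.

\begin{lemma}\label{lem:diag}
Suppose that the restriction of $f$ to a co-countable set $Z$ has a lifting $h\colon Z\to F$. Then $s\to F$ for every $s\in T_f$.
\end{lemma}
\begin{proof}
Suppose $s\not\to F$. Working upwards in $F$, we define a monotone map $d\colon F\to s$ such that $\ell(d(w))\ne\ell(w)$ and $s_{d(w)}\not\to F_w$ for all $w$. Given $w$, let $v$ be the image of its parent, or the root of $s$ if $w$ has no parent. Then $s_v\not\to F_w$. If $\ell(v)\ne\ell(w)$, put $d(w)=v$. Otherwise some child $u$ of $v$ satisfies $s_u\not\to F_w$, and we put $d(w)=u$. Since $s$ is strict, $\ell(u)\ne\ell(w)$.

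Apply the realization of $s$ to the map $(x,y)\mapsto U_s(x,x)$, and fix a $y$ whose slice is mapped into $Z$. This gives a continuous $e\colon\Cc\to Z$ with $f(e(x))=\ell(U_s(x,x))$. Choose $z$ such that $d\circ h\circ e=U_s(z,\cdot)$, and put $w=h(e(z))$. Then
\[\ell(d(w))=\ell(U_s(z,z))=f(e(z))=\ell(w),\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:best}
The map $f\res Z_f$ has a lifting into a forest whose components belong to $T_f$.
\end{lemma}
\begin{proof}
For each strict $t\notin T_f$ with at least two nodes, fix sets $W^t_v$ showing that $f$ omits $t$. For $x\in Z_f$, put
\[f'(x)=\bigl(f(x),\{(t,v):x\in W^t_v\}\bigr).\]
Let $P'$ be the range of $f'$, ordered coordinatewise. Lift $f'$ to a forest over $P'$ and keep only the first coordinates of the labels. Replace each component by a strict tree that maps to and from it. This gives a lifting of $f\res Z_f$. For each of its components $t$ there is a monotone map $\varphi\colon t\to P'$ such that the first coordinate of $\varphi(v)$ is $\ell(v)$. Choose $x_v\in Z_f$ with $f'(x_v)=\varphi(v)$.

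If $t$ has one node, its label has an uncountable fibre, so $t\in T_f$. Suppose that $t$ has more nodes and $t\notin T_f$. The root $v$ satisfies $x_v\in W^t_v$. Whenever $x_v\in W^t_v$, the equality $f(x_v)=\ell(v)$ gives a child $u$ with $x_v\in W^t_u$. Since $\varphi(u)\ge\varphi(v)$, also $x_u\in W^t_u$. This produces an infinite path in $t$, which is impossible.
\end{proof}

\subsection{Classification}

\begin{proposition}\label{prop:iso}
Let $f,g\colon\Cc\to P$ be $\Gamma$-maps with the same invariant. Then there is a permutation $\pi$ of $\Cc$ such that $g\circ\pi=f$ and both $\pi$ and $\pi^{-1}$ send sets in $\Gamma$ to sets in $\Gamma$. For $\Gamma=\bP^1_1$, it is a Borel automorphism.
\end{proposition}
\begin{proof}
Let $h$ be a lifting of $f\res Z_f$ with components $t_1,\dots,t_r\in T_f=T_g$. The sets $Z_i=h^{-1}[t_i]$ partition $Z_f$ and belong to $\Gamma$, hence to $\Delta$. Extend $h\res Z_i$ to a $\Gamma$-map $h_i\colon\Cc\to t_i$ by sending all other points to the root.

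We need realizations of the $h_i$ with disjoint ranges. Define $h_i'$ on $\Cc\times\Cc$ by $h_i'(0^k1x,y)=h_i(x)$, and let $h_i'(0^\omega,y)$ be the root. Take continuous injections $e_i'$ with $g\circ e_i'=\ell\circ h_i'$. Choose $y_1,\dots,y_r$ so that the points $e_i'(0^\omega,y_i)$ are distinct. For large $k$, the maps $e_i(x)=e_i'(0^k1x,y_i)$ have disjoint ranges. These ranges lie in $Z_g$, since all labels of a realized tree have uncountable fibres.

Thus $e=\bigcup_i e_i\res Z_i$ is an injection of $Z_f$ into $Z_g$ with $g\circ e=f\res Z_f$. Each $e_i$ is a homeomorphism onto a closed set, so $e$ preserves $\Gamma$ and $\Delta$ under images and preimages. By symmetry there is a similar injection $e'\colon Z_g\to Z_f$. The set
\[S=\textstyle\bigcup_k(e'\circ e)^k\bigl[Z_f\setminus e'[Z_g]\bigr]\]
belongs to $\Delta$. As in the Schr\"oder--Bernstein theorem, use $e$ on $S$ and the inverse of $e'$ on $Z_f\setminus S$. Complete this to $\pi$ by bijections between corresponding countable fibres.
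\end{proof}

\begin{lemma}\label{lem:invariants}
\begin{itemize}
\item[(a)] A pair $(T,c)$, with $c\colon P\to\omega\cup\{\aleph_0,\cont\}$, is the invariant of a $\Gamma$-map if and only if $T$ is a nonempty set of strict trees, closed downwards under $\to$, and $c(p)=\cont$ exactly when the one-point tree labelled $p$ is in $T$.
\item[(b)] Let $r\colon P'\to P$ be monotone, let $f'\colon\Cc\to P'$ be a $\Gamma$-map, and put $f=r\circ f'$. Then $c_f(p)=\sum_{r(q)=p}c_{f'}(q)$. A strict tree $s$ is in $T_f$ if and only if $s\to r(t)$ for some $t\in T_{f'}$, where $r(t)$ is $t$ relabelled by $r$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) We have already seen that the conditions are necessary. Conversely, define $f$ on the space $T\times\Cc^3$, which is homeomorphic to $\Cc$, by $f(t,z,x,y)=\ell(U_t(z,x))$. Then, for each $p$ with $c(p)\le\aleph_0$, change the value to $p$ at $c(p)$ points with $y=0^\omega$, using different points for different $p$. The result is a $\Gamma$-map with $c_f=c$. It realizes every $t\in T$ on the slice $y=1^\omega$. Outside a countable set it lifts to the disjoint union of the trees in $T$, so $T_f\subseteq T$ by Lemma~\ref{lem:diag}.

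(b) The formula for $c_f$ is clear, and $f$ realizes $r(t)$ for each $t\in T_{f'}$. By Lemma~\ref{lem:best}, $f\res Z_{f'}$ lifts to a forest of trees of this form. Now apply Lemma~\ref{lem:diag}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
The structure $\mathfrak K=(\omega\cup\{\aleph_0,\cont\},+)$ is interpretable in Presburger arithmetic, so its theory is decidable. Given a formula $\varphi(X_1,\dots,X_n)$ and a set $T$ of strict trees over $P_n$, we compute a formula $\varphi_T(c)$ about $\mathfrak K$, with one variable for each element of $P_n$. It will have the property that a tuple with invariant $(T,c)$ satisfies $\varphi$ if and only if $\mathfrak K\models\varphi_T(c)$.

An inclusion says that certain values of $c$ are zero. Boolean connectives are immediate. Consider $\exists X_{n+1}\,\psi$, and let $r\colon P_{n+1}\to P_n$ be the map that deletes $n+1$. We claim that a tuple with invariant $(T,c)$ satisfies this formula exactly when there is an invariant $(T',c')$ over $P_{n+1}$ that satisfies $\psi_{T'}(c')$ and is sent to $(T,c)$ by the rule in Lemma~\ref{lem:invariants}(b). Necessity is clear. For sufficiency, take an $(n+1)$-tuple with invariant $(T',c')$. Proposition~\ref{prop:iso} gives an automorphism of the structure that moves its first $n$ entries to the given tuple. By Lemma~\ref{lem:invariants}, the condition is a finite disjunction, over $T'$, of computable formulas about $\mathfrak K$. For $n=0$ there is only one invariant, so we can decide all sentences.

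For $\An$, assign to a tuple of analytic sets the invariant of the tuple of complements. Borel automorphisms of $\Cc$ induce automorphisms of $\An$, so only the atomic formulas $X_i\cong X_j$ need attention. Over $P_1$ there is exactly one strict tree with two nodes. If a coanalytic set realizes it, the set is not Borel. If the set omits it, the witness attached to the leaf is its complement, so the set is Borel. Hence Borelness can be read off the invariant, and all non-Borel coanalytic sets have the same invariant. By Proposition~\ref{prop:iso} and the Lusin--Souslin theorem, two analytic sets are therefore isomorphic exactly when both are non-Borel, or both are Borel and have equal cardinality. Lemma~\ref{lem:invariants}(b) expresses this in terms of $(T,c)$.
\end{proof}

The lattices $(\bS^1_n,\subseteq)$ and $(\bP^1_n,\subseteq)$ are dual to each other, so we obtain the following.

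\begin{corollary}\label{cor:pd}
Under projective determinacy, the lattices of $\bP^1_1,\bS^1_2,\bP^1_3,\dots$ sets are elementarily equivalent, and every $(\bS^1_n,\subseteq)$ has a decidable theory.
\end{corollary}

For Wadge degrees, the positive direction follows from known results.

\begin{proposition}\label{prop:wadge}
If all analytic games are determined, then $\Th(\Wd)$ is decidable.
\end{proposition}
\begin{proof}
By Wadge's lemma, the non-Borel analytic sets form a single greatest degree. The Borel degrees are arranged in a well-ordered sequence of levels, of some length $\nu<\omega_2$ \cite{wadge,al}. Each level is a single degree or an incomparable pair. Level $0$ is a pair, successor levels alternate, and a limit level is single exactly when it has countable cofinality. The set of single levels is thus definable in the monadic theory of $(\nu,<)$, which is decidable by B\"uchi's theorem on ordinals below $\omega_2$ \cite{buchi}. The order $\Wd$ is interpretable in $(\nu,<)$ expanded by this set.
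\end{proof}

\section{Independence}\label{sec:ind}

In this section we fix a real $a\subseteq\omega$ such that $a^\#$ does not exist. The sets that we construct must be independent, and they must also resist being split into Borel pieces.

\begin{definition}
A set $A\subseteq\Nn$ is \emph{indecomposable} if for every Borel $R\subseteq\Nn$ there is a continuous injective reduction of $A$ to itself whose range is contained in $R$ or disjoint from $R$.
\end{definition}

\begin{theorem}\label{thm:ind}
There are analytic sets $A_s\subsetneq\Nn$, indexed by the nonempty finite sets $s\subseteq\omega$, such that:
\begin{itemize}
\item[(a)] $A_s$ is indecomposable and $\bigoplus_iA_s\le_1A_s$;
\item[(b)] if $k\in s$, then $A_{\{k\}}\le_1A_s$;
\item[(c)] if $k\notin\bigcup_is_i$, then $A_{\{k\}}\not\le_B\bigoplus_iA_{s_i}$.
\end{itemize}
\end{theorem}

We construct the complements of these sets. A point of the basic set $K_k$ below presents a level $L_\kappa[a]$ in full, but presents the ordinals beyond $\kappa$ only as a bare well-order. A Borel function cannot recover many constructible sets from a bare well-order. This will prevent reductions between the sets $K_k$.

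\subsection{Kinds of singular cardinals}

Following Friedman \cite{friedman99}, use the sequence of Theorem~\ref{thm:square} to define
\[n(\alpha)=n(\ot(C_\alpha))+1\]
if $\alpha$ is a singular limit ordinal of $L[a]$, and $n(\alpha)=0$ otherwise.

\begin{lemma}\label{lem:kinds}
There are singular cardinals $\lambda_k$ and sentences $\varphi_k$, for $k\in\omega$, such that $(L_{\lambda_k^+}[a],\in,a)\models\varphi_l$ if and only if $l=k$.
\end{lemma}
\begin{proof}
We show by induction on $j$ that if $\cf(\gamma)\ge\aleph_{2j+1}$, then every club in $\gamma$ contains an $\alpha$ with $n(\alpha)\ge j$. The case $j=0$ is trivial. For the step, put $\kappa=\aleph_{2j+1}$, and let $D$ be a club in an ordinal of cofinality at least $\kappa^{++}$. Let $\alpha$ be the element of $D$ with index $\kappa^++\kappa$. Then $\cf(\alpha)=\kappa<|\alpha|$, so $\alpha$ is singular in $L[a]$ by Theorem~\ref{thm:cover}(b). The ordinals $\beta<\alpha$ that belong to $D$ and are limit points of $C_\alpha$ form a club in $\alpha$. For such $\beta$ we have $C_\beta=C_\alpha\cap\beta$, so the ordinals $\ot(C_\beta)$ form a club in $\ot(C_\alpha)$, which has cofinality $\kappa$. By the induction hypothesis, one of these $\beta$ satisfies $n(\ot(C_\beta))\ge j$. Then $n(\beta)\ge j+1$.

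Apply this to the club of uncountable limit cardinals below $\aleph_{\omega_{2j+1}}$, all of which are singular. We see that $n$ is unbounded on the singular cardinals. Choose $\lambda_k$ so that the numbers $n(\lambda_k)$ are distinct. By Theorem~\ref{thm:cover}(a), $\lambda_k$ is the largest cardinal of $L_{\lambda_k^+}[a]$. By Theorem~\ref{thm:square}(c), we can let $\varphi_k$ say that the value of $n$ at the largest cardinal is the natural number $n(\lambda_k)$.
\end{proof}

Here $\xi<\beta$ is called a cardinal of $L_\beta[a]$ if $L_\beta[a]$ contains no function from a smaller ordinal onto $\xi$.

\begin{definition}
$K_k$ is the set of all $\tuple{m,v}$ such that, for some $\kappa<\beta$:
\begin{itemize}
\item $m$ codes $L_\kappa[a]$, and $v\in\WO$ has order type $\beta$;
\item $\kappa$ is the largest cardinal of $L_\beta[a]$, and $(L_\beta[a],\in,a)\models\varphi_k$.
\end{itemize}
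\end{definition}

Each $K_k$ is coanalytic.

\subsection{Indecomposable hulls}

A \emph{node} is a point $p=1\cat\tuple{m,c,u}$ of $\Nn$ such that $m$ codes some $L_\gamma[a]$ and $c$ is a Borel code of rank at most $\gamma$. The ordinal $\gamma$ is the \emph{height} of $p$, and $F_c(p)$ is its \emph{successor}. Note that the function is applied to the whole point $p$. The set of nodes is coanalytic. The nodes of a given countable height form a Borel set, on which the successor function is Borel.

\begin{definition}
For $H\subseteq\Nn$, the \emph{hull} $H^*$ is the set of points $p$ for which there is a finite sequence $p=p_0,\dots,p_j$ such that each $p_i$ with $i<j$ is a node with successor $p_{i+1}$, and $p_j=0\cat x$ for some $x\in H$.
\end{definition}

A node belongs to $H^*$ exactly when its successor does.

\begin{lemma}\label{lem:hull}
If $H$ is coanalytic, then $H^*$ is coanalytic and indecomposable. Moreover, $H\le_1H^*$ and $\bigoplus_iH^*\le_1H^*$.
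\end{lemma}
\begin{proof}
On nodes, the successor relation agrees with an analytic relation. So if $Y$ is coanalytic, then so is the set of nodes all of whose successors lie in $Y$. Hence $H^*$ is a countable union of coanalytic sets. The map $x\mapsto0\cat x$ reduces $H$ to $H^*$.

For any Borel function $F$, we can choose a code $c$ for $F$ and a code $m$ for a sufficiently high level of $L[a]$. Then every $1\cat\tuple{m,c,u}$ is a node whose successor is its image under $F$. Do this first for a function that sends each point $1\cat\tuple{m',c',i\cat x}$ to $x$. Then $u\mapsto1\cat\tuple{m,c,u}$ reduces $\bigoplus_iH^*$ to $H^*$.

Now let $R$ be Borel. Take a Borel function that sends each $p=1\cat\tuple{m',c',\tuple{x,y}}$ to $x$ if $p\in R$, and to $y$ if $p\notin R$. Choose $m,c$ for this function, and put $e(x,y)=1\cat\tuple{m,c,\tuple{x,y}}$. Consider the game in which I produces $x$, II produces $y$, and II wins if $e(x,y)\in R$. It is Borel, hence determined. If II wins with the continuous response $\tau$, then $x\mapsto e(x,\tau(x))$ is a continuous injection into $R$, and the successor of $e(x,\tau(x))$ is $x$. So this map reduces $H^*$ to itself. If I wins with the response $\sigma$, then $y\mapsto e(\sigma(y),y)$ does the same outside $R$.
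\end{proof}

Put $H_{\{k\}}=K_k^*$, and for $|s|\ge2$ put $H_s=(\bigoplus_{k\in s}H_{\{k\}})^*$. Let $A_s=\Nn\setminus H_s$. Lemma~\ref{lem:hull} gives parts (a) and (b) of Theorem~\ref{thm:ind}.

\subsection{A generic well-order}\label{sub:generic}

Fix a singular cardinal $\lambda$. Let $V_1$ be a generic extension of $V$ obtained by collapsing $\lambda$ to $\omega$ with finite conditions. We now work in $V_1$. The symbol $\lambda^+$ keeps its meaning from $V$, so that
\[\omega_1=\lambda^+=(\lambda^+)^{L[a]}.\]
In particular, $L_{\lambda^+}[a]$ contains uncountably many subsets of the countable ordinal $\lambda$.

Let $\bbq$ be the forcing whose conditions are the finite injective sequences of countable ordinals. It adds a bijection from $\omega$ onto $\lambda^+$. Let $\dot w$ name the resulting well-order on $\omega$, which has type $\lambda^+$.

The following lemma is a form of Steel's retagging argument \cite{steel78}. It rests on the classical back-and-forth analysis of ordinals.

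\begin{lemma}\label{lem:few}
Let $f\colon\LO\to2^\lambda$ be Borel. There are only countably many $X\subseteq\lambda$ in $V_1$ such that some condition forces $f(\dot w)=X$.
\end{lemma}
\begin{proof}
For countable $\gamma$, write $\alpha\equiv_\gamma\alpha'$ if either $\alpha=\alpha'$, or $\alpha=\omega^\gamma\delta+\rho$ and $\alpha'=\omega^\gamma\delta'+\rho$ with $\delta,\delta'>0$ and $\rho<\omega^\gamma$. Every ordinal is equivalent to one below $\omega^\gamma\cdot2$.

The values of a condition cut $\omega_1$ into finitely many bounded intervals, possibly empty, and one unbounded interval. Call the order types of the bounded intervals its \emph{gaps}. Write $p\sim_\gamma q$ if $p$ and $q$ have the same length, their values are ordered in the same way, and corresponding gaps are $\equiv_\gamma$-equivalent. This relation has countably many classes, and it becomes finer as $\gamma$ grows.

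\begin{claim}
If $p\sim_{\gamma+1}q$ and $p'$ extends $p$, then $p'\sim_\gamma q'$ for some extension $q'$ of $q$.
\end{claim}

We treat each interval separately. In the unbounded interval, and in bounded intervals of equal type, copy the positions of the new values. The remaining pairs of intervals have types $\omega^{\gamma+1}\delta+\rho$ and $\omega^{\gamma+1}\delta'+\rho$, with $\delta,\delta'>0$ and $\rho<\omega^{\gamma+1}$. Copy the new values that lie in the final part of type $\rho$. Match the earlier new values from left to right, giving each a preceding gap that is below $\omega^\gamma\cdot2$ and is $\equiv_\gamma$-equivalent to the original one. These finitely many values fit below $\omega^{\gamma+1}$. The one remaining gap has type $\omega^{\gamma+1}\delta_1+\rho_1$ on one side and $\omega^{\gamma+1}\delta'+\rho_1$ on the other, where $\delta_1>0$ and $\rho_1\le\rho$. These types are $\equiv_\gamma$-equivalent, and the Claim follows.

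Say that $\gamma$ \emph{controls} a Borel set $B\subseteq\LO$ if the truth of $p\Vdash\dot w\in B$ depends only on the $\sim_\gamma$-class of $p$. By the Claim, $1$ controls each set $\{w:i<_wj\}$. A condition forces $\dot w\notin B$ exactly when no extension forces $\dot w\in B$. So, by the Claim again, if $\gamma$ controls $B$, then $\gamma+1$ controls its complement. A countable intersection is controlled by the supremum of the controlling ordinals. Hence every Borel set is controlled by a countable ordinal.

Choose one $\gamma$ that controls all the sets $\{w:\xi\in f(w)\}$ for $\xi<\lambda$. If $p$ forces $f(\dot w)=X$, then $X$ is determined by the $\sim_\gamma$-class of $p$.
\end{proof}

From now on, a Borel function on $\LO$ may be partial, with a Borel domain. A condition that forces something about $f(\dot w)$ is understood to force that this value is defined.

\begin{lemma}\label{lem:nolevel}
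Let $f$ be a Borel function from $\LO$ to $\Nn$, and let $\gamma\ge\lambda^+$. No condition forces that $f(\dot w)$ codes $L_\gamma[a]$.
\end{lemma}
\begin{proof}
For a relation $m$ on $\omega$, say recursively that $j$ \emph{represents} $\xi$ if each $m$-predecessor of $j$ represents some ordinal below $\xi$, and each ordinal below $\xi$ is represented by an $m$-predecessor of $j$. For countable $\xi$, this is a Borel property of $m$. Let $f_i(w)$ be the set of $\xi<\lambda$ that are represented, in the relation $f(w)$, by a predecessor of $i$. Put $f_i(w)=\emptyset$ if $f(w)$ is undefined. Each $f_i$ is Borel.

Suppose that $q$ forces that $f(\dot w)$ codes $L_\gamma[a]$. Then for every $X\subseteq\lambda$ in $L_{\lambda^+}[a]$ there are $i$ and an extension of $q$ that forces $f_i(\dot w)=X$. There are uncountably many such $X$, contrary to Lemma~\ref{lem:few}.
\end{proof}

\begin{definition}
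A coanalytic set $H$ is \emph{attainable} if there are a Borel function $f$ from $\LO$ to $\Nn$ and a condition $q$ such that $f^{-1}[H]\subseteq\WO$ and $q\Vdash f(\dot w)\in H$.
\end{definition}

\begin{lemma}\label{lem:attain}
\begin{itemize}
\item[(a)] If $H$ is attainable and $H\le_BH'$, where $H'$ is coanalytic, then $H'$ is attainable.
\item[(b)] If $\bigoplus_iH_i$ is attainable, then some $H_i$ is attainable.
\item[(c)] If $H^*$ is attainable, then $H$ is attainable.
\item[(d)] If $\lambda=\lambda_k$, then $K_l$ is attainable exactly when $l=k$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), compose $f$ with the reduction. For (b), extend $q$ to decide the first digit $i$ of $f(\dot w)$, restrict $f$ to the points where this digit is $i$, and delete the digit.

(c) Let $f,q$ witness that $H^*$ is attainable. Extend $q$ so that it decides the length $j$ of the sequence $f(\dot w)=p_0,\dots,p_j$ and the heights $\gamma_i$ of the nodes $p_i$, $i<j$. We construct Borel functions $f_i$ such that $q\Vdash f_i(\dot w)=p_i$ and $f_i^{-1}[H^*]\subseteq\WO$. Start with $f_0=f$. Given $f_i$ with $i<j$, apply Lemma~\ref{lem:nolevel} to the $m$-coordinate of $f_i$. It shows that $\gamma_i$ is countable in $V_1$. So the successor function on the nodes of height $\gamma_i$ is a Borel function of $V_1$, and we let $f_{i+1}$ be its composition with $f_i$. Finally, restrict $f_j$ to the points where its value begins with $0$, and delete this digit. The resulting function shows that $H$ is attainable.

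(d) Fix a code $m$ for $L_\lambda[a]$. The function $w\mapsto\tuple{m,w}$ shows that $K_k$ is attainable, because $L_{\lambda^+}[a]$ has largest cardinal $\lambda$ and satisfies $\varphi_k$.

Conversely, let $f,q$ witness that $K_l$ is attainable. We may assume that $q$ decides the ordinals $\kappa<\beta$ associated with $f(\dot w)$. By Lemma~\ref{lem:nolevel}, $\kappa<\lambda^+$.

Suppose that $\beta<\lambda^+$. Let $D$ be the set of $w$ such that $f(w)=\tuple{m',v}$ for a code $m'$ of $L_\kappa[a]$ and a well-order $v$ of type $\beta$. This set is Borel, and $D\subseteq f^{-1}[K_l]\subseteq\WO$. So the order types in $D$ are bounded by some $\alpha<\lambda^+$, and this remains true after forcing with $\bbq$. But $q$ forces $\dot w\in D$, a contradiction.

Thus $\beta\ge\lambda^+$. Then $\lambda$ is a cardinal of $L_\beta[a]$, and no ordinal strictly between $\lambda$ and $\lambda^+$ is one. It follows that $\kappa=\lambda$. If $\beta>\lambda^+$, then $\lambda^+$ would be a larger cardinal of $L_\beta[a]$. So $\beta=\lambda^+$, and $L_{\lambda^+}[a]$ satisfies $\varphi_l$. By Lemma~\ref{lem:kinds}, $l=k$.
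\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ind}]
Parts (a) and (b) have been proved. Fix $k$ and form $V_1$ with $\lambda=\lambda_k$. The set $K_k$ is nonempty after forcing with $\bbq$, hence in $V$ by Shoenfield's theorem. As $k$ was arbitrary, $A_s\ne\Nn$ for all $s$.

Suppose that $A_{\{k\}}\le_B\bigoplus_iA_{s_i}$ in $V$. Then $K_k\le_B\bigoplus_iH_{s_i}$ in $V$, and hence in $V_1$. By parts (d) and (a) of Lemma~\ref{lem:attain}, the sum is attainable. By parts (b) and (c), some $K_l$ with $l\in\bigcup_is_i$ is attainable. By part (d), $l=k$. This proves (c).
\end{proof}

\section{Undecidability}\label{sec:undec}

\begin{theorem}\label{thm:undec}
If some real has no sharp, then $\Th(\An)$ and $\Th(\Wd)$ are many-one equivalent to the full second-order theory of $(\omega,+,\cdot)$.
\end{theorem}

Analytic sets and Borel functions have real codes, and $\subseteq$, $\cong$ and $\le_W$ are definable in the codes. So both theories reduce to second-order arithmetic. For the other reduction we treat the two structures together.

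A \emph{$\sigma$-semilattice} is a preorder in which every nonempty countable subset has a least upper bound. We write $\equiv$ for the associated equivalence. An element $x$ is \emph{prime} if $x\le y\vee z$ implies $x\le y$ or $x\le z$. It is a \emph{component} of $g$ if it is prime and there is a $b$ with $g\equiv x\vee b$ and $x\not\le b$. We call $b$ a \emph{witness} for $x$. These notions are first-order.

\begin{lemma}\label{lem:components}
The following hold in every $\sigma$-semilattice.
\begin{itemize}
\item[(a)] Let $x_i$, $i\in\omega$, be primes with $x_i\not\le\bigvee_{j\ne i}x_j$. Up to equivalence, they are exactly the components of $\bigvee_ix_i$.
\item[(b)] Let $g$ be arbitrary and let $Z$ be a nonempty countable set of components of $g$. A component of $g$ is below $\bigvee Z$ if and only if it is equivalent to a member of $Z$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Each $x_i$ is clearly a component. Let $x$ be any component, with witness $b$. Some $x_i$ is not below $b$, so $x_i\le x$ by primeness. Then $x\not\le\bigvee_{j\ne i}x_j$, and primeness of $x$ gives $x\le x_i$.

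(b) First, comparable components are equivalent. Indeed, let $x'\le x$ be components and let $b'$ be a witness for $x'$. Then $x\le x'\vee b'$ and $x\not\le b'$, so $x\le x'$. Now let $x$ be a component, with witness $b$, that is equivalent to no member of $Z$. Each $x'\in Z$ is below $x\vee b$ and is not below $x$, so it is below $b$. Hence $\bigvee Z\le b$, and $x\not\le\bigvee Z$.
\end{proof}

Call an analytic set $A\subseteq\Nn$ \emph{doubling} if $\bigoplus_iA\sqsubseteq A$. Let $\Db$ be the class of doubling sets, preordered by $\sqsubseteq$.

\begin{lemma}\label{lem:semilattices}
$\Db$ is definable in $\An$. Both $\Db$ and $\Wd$ are $\sigma$-semilattices, with least upper bounds given by sums. In each of them, indecomposable sets are prime.
\end{lemma}
\begin{proof}
A set $A$ is doubling exactly when $A\sqsubseteq A\cap R$ and $A\sqsubseteq A\setminus R$ for some Borel $R$. For the nontrivial direction, keep one copy of $A$, split the other copy again, and continue. This gives infinitely many disjoint relatively Borel copies of $A$ inside $A$. Hence $\Db$ is definable.

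A sum of doubling sets is doubling. If $B$ is doubling and $A_i\sqsubseteq B$ for all $i$, then $\bigoplus_iA_i\sqsubseteq\bigoplus_iB\sqsubseteq B$. So sums are least upper bounds in $\Db$. They clearly are in $\Wd$.

Let $A$ be indecomposable and below $B\oplus C\oplus C\oplus\cdots$. The points sent to the first summand determine a Borel set $R$; in the case of $\sqsubseteq$, they form the set $A\cap R$. Compose with a continuous injective reduction of $A$ to itself whose range is inside $R$ or outside $R$. This shows that $A$ is below $B$ or below $C\oplus C\oplus\cdots\equiv C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
Work in either $\Db$ or $\Wd$. For elements $g,h$, define a graph $\Gr(g,h)$. Its vertices are the components of $g$ up to equivalence. Two distinct vertices are adjacent if they lie below a common component of $h$. Call a set of vertices \emph{coded} if it is empty or consists of the vertices below some element $y$. By Lemma~\ref{lem:components}(b), every countable set of vertices is coded, whatever $g$ and $h$ are.

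Fix a countable graph $\Gr_0$, with infinitely many edges, in which a copy of $(\omega,+,\cdot)$ is definable without parameters on a set of vertices \cite[Section~5.5]{hodges}. Call $(g,h)$ \emph{correct} if the same formulas define in $\Gr(g,h)$ the non-negative part of a discretely ordered ring, and induction holds in it for all coded sets. This is a first-order property of $(g,h)$. For a correct pair, the standard numbers form a countable set, which is therefore coded. So all numbers are standard, and all sets of numbers are coded.

We show that a correct pair exists. Index the vertices of $\Gr_0$ by the even numbers and its edges by the odd numbers. With the sets of Theorem~\ref{thm:ind}, put $x_k=A_{\{k\}}$ for each vertex $k$, and put $y_j=A_{\{j,k,l\}}$ for each edge $j$ with ends $k,l$. These sets are doubling and prime. Parts (b) and (c) of Theorem~\ref{thm:ind}, together with Lemma~\ref{lem:compare}, give
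\[x_k\not\le\textstyle\bigvee_{l\ne k}x_l,\qquad y_j\not\le\bigvee_{i\ne j}y_i,\qquad x_k\le y_j\iff k\text{ is an end of }j.\]
For the middle statement, note that $A_{\{j\}}\le y_j$ and that $j$ occurs in the index of no other $y_i$. By Lemma~\ref{lem:components}(a), the elements $g=\bigvee_kx_k$ and $h=\bigvee_jy_j$ satisfy $\Gr(g,h)\cong\Gr_0$. So $(g,h)$ is correct.

Given a sentence $\psi$ of second-order arithmetic, we can now compute a sentence saying that, for some correct pair, $\psi$ holds in the arithmetic defined in $\Gr(g,h)$ with its coded sets. This sentence is true exactly when $\psi$ is true. Since $\Db$ is definable in $\An$, the theorem follows for both structures.
\end{proof}

\section{Decidability as a large cardinal axiom}\label{sec:main}

Let $\theta$ be the following statement:
\begin{quote}
If $B\subseteq A$ are coanalytic, and $B\cap R$ is Borel for every Borel $R\subseteq A$, then $A\setminus B$ is coanalytic.
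\end{quote}
By passing to complements, we can write $\theta$ as a first-order sentence about the lattice $\Lat$.

\begin{theorem}\label{thm:main}
The following are equivalent over $\zfc$:
\begin{itemize}
\item[$(1)$] every real has a sharp,
\item[$(2)$] all analytic games are determined,
\item[$(3)$] the first-order theory of the analytic sets with inclusion and Borel isomorphism is decidable,
\item[$(4)$] the first-order theory of the Wadge degrees of analytic sets is decidable,
\item[$(5)$] the lattice of analytic sets satisfies $\theta$.
\end{itemize}
If these statements fail, then the theories in $(3)$ and $(4)$ are many-one equivalent to true second-order arithmetic.
\end{theorem}
\begin{proof}
Statements (1) and (2) are equivalent by Theorem~\ref{thm:mh}. They imply (3) and (4) by Theorem~\ref{thm:dec} and Proposition~\ref{prop:wadge}. Theorem~\ref{thm:undec} gives the converses and the last assertion. It remains to treat (5).

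$(2)\Rightarrow(5)$. Let $B\subseteq A\subseteq\Cc$ be coanalytic. Apply Lemma~\ref{lem:game} to the $\bP^1_1$-map of the pair $(A,B)$ and the two-node tree whose root has label $\{1\}$ and whose leaf has label $\{1,2\}$. If the tree is realized, there is a continuous injection $e\colon\Cc\to A$ for which $e^{-1}[B]$ is not Borel. Its range is a Borel set $R\subseteq A$ such that $B\cap R$ is not Borel. If the tree is omitted, some coanalytic $W$ contains $A\setminus B$ and is disjoint from $B$. Then $A\setminus B=A\cap W$ is coanalytic.

$(5)\Rightarrow(1)$. Suppose that $a^\#$ does not exist. For a countable ordinal $\alpha$ that is not a cardinal of $L[a]$, let $J(\alpha)$ be the least $\beta>\alpha$ such that $\alpha$ is not a cardinal of $L_\beta[a]$. This ordinal is countable. In the space $\LO\times\LO$, put
\[A=\WO\times\LO,\qquad B=\{(w,v)\in\WO\times\WO: J(|w|)\text{ is defined and equals }|v|\}.\]
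Both sets are coanalytic. On a Borel set $R\subseteq A$, the ordinal $|w|$ is bounded, so $B\cap R$ is a countable union of Borel sets. By $\theta$, there is an analytic set $S$ with $S\cap A=B$.

Take $V_1$ and $\bbq$ as in Subsection~\ref{sub:generic}, with $\lambda=\aleph_\omega$. The equality $S\cap A=B$ holds in $V_1$ and in its extensions by $\bbq$. Since $\lambda^+$ is a cardinal of $L[a]$, every condition forces that the section $S_{\dot w}$ is empty.

In $V_1$, take a countable elementary submodel of a sufficiently large $H(\chi)$ that contains $\lambda$ and a code for $S$. Let $M$ be its transitive collapse and let $\alpha=\omega_1^M$. Then $\lambda<\alpha<\lambda^+$. A filter generic over $M$ for its version of $\bbq$ yields a well-order $w$ of type $\alpha$ with $M[w]\models S_w=\emptyset$. By $\Pi^1_1$ absoluteness, $S_w=\emptyset$ in $V_1$. But $\lambda^+=(\lambda^+)^{L[a]}$, so $J(\alpha)$ is defined and countable in $V_1$. Hence $S_w=B_w\ne\emptyset$, a contradiction.
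\end{proof}

\begin{corollary}
The decidability of $\Th(\An)$, and that of $\Th(\Wd)$, follows from the existence of a measurable cardinal. Each implies that $0^\#$ exists. Hence neither is provable in any extension of $\zfc$ that is consistent with $V=L$.
\end{corollary}

\begin{remark}
The implication from (3) to (1) assumes nothing about the decision procedure. It follows that if any algorithm decides $\Th(\An)$, then the algorithm of Section~\ref{sec:dec} does.
\end{remark}

\section{Further work}

\begin{description}
\item[Inclusion alone] Analytic determinacy makes $\Th(\Lat)$ decidable, and by Theorem~\ref{thm:main} it is equivalent to the correctness of our algorithm for $\Lat$. We have not shown that $\Th(\Lat)$ is undecidable when determinacy fails. The proof in Section~\ref{sec:undec} uses Borel isomorphism to compare sets that lie in disjoint Borel pieces. Is $\Th(\Lat)$ undecidable in $L$? Can it be decidable in a model without $0^\#$?

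\item[Higher levels] Corollary~\ref{cor:pd} gives a decidability theorem at each projective level. Is there a converse for $\bS^1_2$ or $\bS^1_3$ sets, with a suitable notion of isomorphism, that yields inner models with Woodin cardinals? Our argument would need both a replacement for $L[a]$ and more absoluteness.

\item[The order of the line] The last question in \cite{km} concerns the monadic theory of the line with $F_\sigma$ quantifiers. Is the theory with analytic set quantifiers decidable under analytic determinacy? It expresses $\theta$, so it differs in an essential way from the theories of Boolean algebras of sets treated in \cite{manthe}.

\item[The base theory] Our reversal uses cardinals beyond $\aleph_\omega$ and Borel determinacy. Can it be carried out in second-order arithmetic, for fragments of the theory with a fixed number of quantifier alternations?
\end{description}

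\end{document}
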